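\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ot}{\widetilde{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\rim}{rim}
\DeclareMathOperator{\load}{load}
\DeclareMathOperator{\maxout}{maxout}
\DeclareMathOperator{\minin}{minin}

\title{Fully Dynamic Planar Reachability with\\ $\Ot(\sqrt n)$ Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Reachability is the first question one asks about a directed graph. In planar digraphs that undergo arc insertions and deletions it can be answered in sublinear time, but the known bounds depend on whether the drawing of the graph may change.

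Two lines of work mark the state of the art. (1) For arbitrary updates that keep the graph planar, Subramanian [ESA'93] achieved $\Ot(n^{2/3})$ time per operation. Karczmarz and W{\l}odarczyk [2026] recently lowered this to $O(n^{0.664})$, using randomization and amortization. (2) Diks and Sankowski [ESA'07] achieved $\Ot(\sqrt n)$ time, but only for insertions that fit into the current drawing.

We close the gap between the two models, up to amortization and logarithmic factors. We give a deterministic algorithm for arbitrary planarity-preserving updates with \textbf{$\Ot(\sqrt n)$ amortized update time and $\Ot(\sqrt n)$ worst-case query time}. It can also maintain whether the graph is strongly connected.

Our starting point is the hierarchy with additive recourse that Meierhans and Probst Gutenberg introduced for undirected connectivity. We build such a hierarchy from summaries of connected subgraphs, which stay valid when parts of the drawing are moved or mirrored.
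\end{abstract}

\section{Introduction}

The fully dynamic reachability problem asks to maintain a directed graph under arc insertions and deletions, and to report on request whether a vertex $u$ reaches a vertex $v$. For general $n$-vertex digraphs, the OMv conjecture rules out update and query times that are both $O(n^{1-\epsilon})$ \cite{HKNS15}.

Planar digraphs are much more tractable. They have static reachability oracles of near-linear size \cite{Tho04}, and single-source reachability can be maintained under deletions in near-linear total time \cite{IKLS17}. The fully dynamic problem has been studied for more than thirty years, and its complexity has depended on which insertions are allowed.

\paragraph{The Subramanian and Karczmarz-W{\l}odarczyk Algorithms.}
In 1993, Subramanian \cite{Sub93} gave an algorithm that supports every update that keeps the graph planar. It divides the graph into pieces and replaces each piece by a small digraph with the same reachability between boundary vertices. Balancing the cost of recomputing one piece against the cost of searching all the small digraphs gives $\Ot(n^{2/3})$ time per operation.

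This bound stood until October 2026, when Karczmarz and W{\l}odarczyk \cite{KW26} gave a randomized data structure with $O(n^{0.664})$ amortized update and query time. They also obtained $O(n^{0.49})$ time in the offline setting, where all operations are known in advance. The online results share one drawback:
\begin{itemize}
\item \textbf{Distance from the separator bound:} Planar graphs have separators of size $O(\sqrt n)$, but both running times exceed $\sqrt n$ by a polynomial factor.
\end{itemize}

\paragraph{The Diks-Sankowski Algorithm.}
In 2007, Diks and Sankowski \cite{DS07} reached $\Ot(\sqrt n)$ worst-case time per operation by maintaining compressed boundary reachability in a recursive separator decomposition. Their result comes with a restriction:
\begin{itemize}
\item \textbf{Fixed embedding:} An arc can be inserted only if its endpoints lie on a common face of the current drawing. A general planarity-preserving insertion may first require mirroring a subgraph with $\Omega(n)$ vertices.
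\end{itemize}
It has remained open whether $\Ot(\sqrt n)$ time is possible without this restriction.

\paragraph{Our Contribution.}
We show that it is.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that maintains an $n$-vertex digraph $G$, initially without arcs, under arbitrary arc insertions and deletions that keep $G$ planar. It processes any $t$ updates in total time $\Ot(n+t\sqrt n)$. At any time, it decides whether a given vertex reaches another in worst-case time $\Ot(\sqrt n)$.
\end{theorem}

The algorithm is online, and the updates carry no information about embeddings. It improves the exponent of \cite{KW26} from $0.664$ to $1/2$ and needs no randomness. The same data structure maintains a global property as well.

\begin{corollary}\label{cor:strong}
Within the same time bounds, one can maintain whether $G$ is strongly connected.
\end{corollary}

For comparison, the more general task of maintaining all strongly connected components of a planar digraph can be done with $\Ot(n^{6/7})$ update time \cite{KS24}.

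\subsection{Overview}

\paragraph{Hierarchies with Additive Recourse.}
Many dynamic algorithms keep a sequence of shrinking graphs, each computed from the one before. If a change on one level causes $\tau$ changes on the next, then $L$ levels turn one update into $\tau^L$ changes. Meierhans and Probst Gutenberg \cite{MP25} showed how to avoid this for undirected connectivity; see also \cite{MPY26}. In their hierarchy, an update passes at most one destructive change from each level to the next. Everything that is added to compensate for it is handed to the top without being processed on the way, and periodic rebuilds remove the clutter. The contributions of the levels therefore add up instead of multiplying. We carry this idea over to directed planar graphs.

\paragraph{Reachability in Such a Hierarchy.}
We reduce to maximum degree three and maintain a laminar family of connected subgraphs, called \emph{pieces}. The edges leaving a piece are its \emph{ports}. Each piece stores a \emph{summary}, which is a digraph of size near-linear in the number of ports that has the same reachability between them.

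When a vertex is affected by an update, we delete the pieces that contain it. Their children keep their summaries and are handed to all higher levels as they are. Nothing is repaired until the next rebuild.

A summary speaks only about its own subgraph. It stays correct if that subgraph is moved or mirrored. A \emph{flip}, which cuts out part of the drawing along at most two vertices and reattaches it, therefore costs no more than $O(1)$ edge updates. Holm and Rotenberg \cite{HR20} showed that $O(\log n)$ amortized flips per update suffice to maintain an embedding.

\paragraph{Controlling the Number of Ports.}
A rebuild has no time to look inside the pieces of the previous level. Its separators must go around them, which costs a constant factor in their length. Over $\log n$ levels this loss would be polynomial.

Far fewer levels suffice. A good partition into $q$ pieces has about $\sqrt{nq}$ ports, so we can afford to process it once every $\sqrt q$ updates. We can thus go from $q$ pieces to $\sqrt q$ pieces in a single level. This gives at most $\log\log n$ levels, and a constant loss per level is polylogarithmic overall. The recourse of each level is polylogarithmic, and multiplying it would cost a factor $(\log n)^{\Theta(\log\log n)}$. Additive recourse avoids this factor.

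\paragraph{Computing Summaries.}
Suppose that the ports $1,\dots,k$ of a piece lie on one face, in this order. For $x<y$, port $x$ reaches port $y$ exactly if $x$ reaches some port $\ge y$ and $y$ is reached from some port $\le x$. A few numbers per port thus describe all reachabilities. They can be read off the summaries of the children in linear time.

If the ports lie on two faces, the piece is drawn in an annulus. We unroll it into an infinite strip, where the same reasoning applies. For this, summaries must remember how often a walk can wind around the annulus. We prove a separator lemma that never creates a third face with ports.

\paragraph{Relation to Earlier Techniques.}
The crossing argument behind the summaries is classical \cite{Sub93,DS07,IKLS17}, and fast merging of boundary reachability already underlies \cite{DS07}. We give a self-contained version that suits our pieces. The separator lemma combines the layers and root paths of \cite{LT79,Mil86,Tho04}, weights as in \cite{GM90}, and the two-boundary rule of top trees \cite{AHLT05}. We apply it in the manner of Frederickson's $r$-divisions \cite{Fre87}. Using $\log\log n$ levels to absorb a constant loss per level appears in \cite{FNP23}. What is new is a hierarchy of planar pieces that survives changes of the embedding and keeps $\Ot(\sqrt n)$ ports at the top.

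\section{Preliminaries}

\paragraph{Misc.}
Logarithms are binary, and $\Ot(\cdot)$ hides factors $\log^{O(1)}n$. We assume that $n$ exceeds a large constant.

\paragraph{Graphs.}
We view a digraph as a simple undirected graph in which every edge has one or two permitted directions. A walk is \emph{directed} if it uses edges only in permitted directions. A vertex $x$ \emph{reaches} $y$ if there is a directed walk from $x$ to $y$. Connectivity and components refer to the undirected graph unless we say ``strongly''. Auxiliary plane graphs may have loops and parallel edges.

\paragraph{Embeddings.}
An embedding is given by the \emph{rotation} at each vertex, that is, the clockwise order of its edges. Each component is drawn on its own sphere. A \emph{corner} is the gap between two consecutive edges of a rotation. \emph{Mirroring} reverses rotations. We use the following consequence of the Jordan curve theorem.

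\begin{fact}\label{fact:cross}
Let a graph be drawn in a closed disk. If the ends of two walks are four distinct points that alternate along the boundary, then the walks share a vertex. If both walks are directed, then the start of each reaches the end of the other.
\end{fact}

\paragraph{Dynamic Embeddings.}
A \emph{flip} takes a closed curve that meets the graph in one or two vertices and cuts out the part on one side. It possibly mirrors this part, and then reattaches it at the same vertices, possibly in other corners. A flip is specified by $O(1)$ corners. The following is the only non-elementary result that we use.

\begin{theorem}[Holm and Rotenberg \cite{HR20}, Theorem 2 and its flip analysis]\label{thm:HR}
There is a deterministic algorithm that maintains an embedding of a simple planar $n$-vertex graph, initially without edges, under insertions and deletions that keep it planar. A deletion only removes the edge. An insertion performs a sequence of flips, each given by its corners, and then adds the edge. Any $t$ updates take $\Ot(n+t)$ time and perform $O(t\log n)$ flips. The neighbors of an edge in the current rotations can be found in $O(\log^2 n)$ time.
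\end{theorem}

\section{Dynamic Reachability via a Hierarchy of Pieces}

In this section we prove Theorem~\ref{thm:main}. We run the algorithm of Theorem~\ref{thm:HR} on $G$ throughout, and begin by reducing to a plane graph $\Gamma$ of maximum degree three. We call the vertices of $\Gamma$ \emph{nodes}.

For every vertex $v$ of $G$ and every incident edge $e$, there is a node $(v,e)$. For $e=uv$, the nodes $(u,e)$ and $(v,e)$ are joined by an edge with the permitted directions of $e$. Distinct nodes $(v,e)$ and $(v,e')$ are joined by one two-way edge if $e$ and $e'$ are consecutive at $v$. Thus a vertex of degree at least three becomes a cycle, and $\Gamma$ inherits an embedding from $G$. It has at most $6n$ nodes. A vertex $u$ reaches a vertex $v\ne u$ in $G$ if and only if neither is isolated and an arbitrary node of $u$ reaches an arbitrary node of $v$ in $\Gamma$.

An update to $G$ consists of \emph{steps}. A step is a flip, the addition or removal of an edge, or a change of the permitted directions of an edge. A step \emph{touches} the two nodes of the edge concerned, if there is one. It also touches every node $(v,e)$ such that $e$ bounds a corner at $v$ that the step cuts, fills or merges.

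\begin{claim}\label{clm:touch}
Any $t$ updates cause $O(t\log n)$ touches, and $\Gamma$ can be maintained in total time $\Ot(n+t)$. Let $X$ be a connected set of nodes that is not touched during some period. Then the edges incident to $X$ and their directions do not change, and the rotations of the nodes in $X$ are either all preserved or all reversed.
\end{claim}
\begin{proof}
A step touches $O(1)$ nodes. An edge of $\Gamma$ that appears, disappears or changes its directions has two touched ends. So after an update it suffices to look up the new neighbors of the touched nodes, and the bounds follow from Theorem~\ref{thm:HR}.

Only flips change the rotation of an untouched node. Every edge of $\Gamma$ between the part that a flip cuts out and the rest passes through a corner that is cut, so it has two touched ends. Hence $X$ lies entirely inside or entirely outside that part.
\end{proof}

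\subsection{The Main Algorithm}

\begin{definition}[Piece]
Let $X$ be a nonempty set of nodes such that $\Gamma[X]$ is connected. A \emph{port} of $X$ is an edge with exactly one end in $X$, its \emph{inner end}. We draw it as a half-edge dangling from that end, and write $\partial X$ for the set of ports. A \emph{hole} of $X$ is a face of $\Gamma[X]$ that contains a port. We call $X$ a \emph{piece} if it has at most two holes.
\end{definition}

Single nodes are pieces. An edge between two disjoint pieces counts as one port of each. A port $p$ of $X$ \emph{reaches} a port $q$ of $X$ if the inner end of $p$ reaches that of $q$ in $\Gamma[X]$.

Every piece $X$ stores a \emph{record}, which is defined in Section~\ref{sec:records}. The record includes the \emph{summary} of $X$. This is a digraph with $O(|\partial X|\log n)$ arcs that has the ports among its vertices and has the same reachability between them as $X$. A record remains valid for as long as $X$ is not touched.

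For a family $\cX$ of disjoint pieces, the \emph{union graph} $U(\cX)$ is the disjoint union of their summaries, with the following arcs added. For each edge between two of the pieces, we join its two ports in each permitted direction. One port reaches another in $U(\cX)$ if and only if the same holds for their inner ends in $\Gamma[\bigcup\cX]$. To see this, cut a walk at the edges between pieces.

We arrange pieces in a rooted forest in which every inner piece is the disjoint union of at least two children. The \emph{load} of an inner piece $Y$ is $\load(Y)=\sum_X|\partial X|$, summed over its children $X$. It bounds both the number of children and $|\partial Y|$. One level of the hierarchy is built by the following lemma, which is proved in Section~\ref{sec:rebuild}.

\begin{lemma}[Coarsening]\label{lem:coarsen}
There is a constant $K\ge2$ with the following property. Let the nodes be partitioned into pieces, called \emph{atoms}, with at most $b$ ports each and at most $P$ ports in total. Let $\rho\ge1$. Given the records of the atoms that have ports, we can compute in time $O(P\log^3 n)$ a forest of pieces, with records, whose leaves are the atoms, such that
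\begin{enumerate}
\item the forest has height at most $K\log n$,
\item every inner piece has load at most $Kb\sqrt\rho$, and
\item the roots have at most $KP/(2\sqrt\rho)$ ports in total.
\end{enumerate}
\end{lemma}

Let $D=\lceil K\log^2 n\rceil+1$, and define
\[
q_i=n^{2^{-i}},\qquad b_i=3K^i\sqrt{n/q_i},\qquad P_i=18K^i\sqrt{nq_i},\qquad x_i=\lfloor q_i/D\rfloor .
\]
Let $L$ be the largest index with $q_L\ge D$. Then $L\le\log\log n$, $q_L<D^2$ and $K^L=\Ot(1)$.

The data structure is a forest of pieces whose leaves are the single nodes. Leaves have \emph{level} $0$. Inner pieces have a level in $\{1,\dots,L\}$, and levels do not decrease towards the roots. Let $\cP_i$ be the partition of the nodes into the maximal pieces of level at most $i$. For each $i$, we keep a list of the pieces of $\cP_i$ that have ports. For $i\ge1$, we also count the touches since level $i$ was last rebuilt. The operations are as follows.

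\begin{enumerate}
\item \underline{Update:} We pass the update to Theorem~\ref{thm:HR} and collect the touched nodes. For each of them, we delete its proper ancestors from the top down. When a piece of level $j$ is deleted, its children replace it in $\cP_j,\dots,\cP_L$. We then change $\Gamma$ at the touched nodes and increase the counters.

\item \underline{Rebuild:} After an update, let $i\ge1$ be the smallest level whose counter is at least $x_i$, if there is one. We discard all pieces of level at least $i$. Then, for $j=i,\dots,L$, we apply Lemma~\ref{lem:coarsen} to $\cP_{j-1}$ with $b=b_{j-1}$, $P=P_{j-1}$ and $\rho=q_j$. The new pieces get level $j$, and counter $j$ is reset.

\item \underline{Query $(u,v)$:} The answer is immediate if $u=v$ or if one of them is isolated. Otherwise, choose nodes $\hat u$ of $u$ and $\hat v$ of $v$. Let $\cX$ be the partition that $\cP_L$ would become if we deleted the proper ancestors of $\hat u$ and $\hat v$. We test by a graph search whether a port of $\{\hat u\}$ reaches a port of $\{\hat v\}$ in $U(\cX)$. The forest is not modified.
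\end{enumerate}

An inner piece is deleted as soon as one of its nodes is touched, so all stored records are valid. The efficiency of the algorithm rests on the following invariant, which we prove in Section~\ref{sec:analysis}.

\begin{invariant}\label{inv:main}
Between operations, for every $0\le i\le L$, each piece of $\cP_i$ has at most $b_i$ ports, each inner piece of level $i$ has load at most $b_i$, and $\cP_i$ has at most $P_i$ ports in total.
\end{invariant}

\subsection{Implementing the Records}\label{sec:records}

A record has a topological part, the \emph{core}, and a reachability part, the summary.

\paragraph{Cores and Windings.}
Every piece $X$ comes with a spanning tree $T_X$ of $\Gamma[X]$, which is not stored. Contracting $T_X$ leaves one vertex with loops and dangling ports. Two ports lie in the same hole if and only if no loop separates them. We call a loop \emph{essential} if it has ports on both sides.

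If $X$ has at most one hole, then no loop is essential. We delete all loops. The remaining vertex, with its rotation $a_1,\dots,a_k$ of ports, is the \emph{core} of $X$.

If $X$ has two holes $A$ and $B$, then the essential loops are those that separate $A$ from $B$. There is at least one. Any two of them are \emph{parallel}, meaning that no port lies between them. We keep one essential loop $\lambda$ and delete all other loops. This is the core of $X$. Its rotation has the form
\[
\lambda^-,\ a_1,\dots,a_k,\ \lambda^+,\ a'_{k'},\dots,a'_1 ,
\]
where the $a_i$ are the ports in $A$, the $a'_i$ are the ports in $B$, and $\lambda^\pm$ are the ends of $\lambda$. We orient $\lambda$ from $\lambda^+$ to $\lambda^-$, and orient the other essential loops in parallel with it.

For a traversal of an edge of $\Gamma[X]$, let $\omega_X$ be $+1$ if it follows an essential loop, $-1$ if it goes against one, and $0$ otherwise. The \emph{winding} of a walk is the sum of these values. If $X$ has fewer than two holes, then $\omega_X=0$.

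The record contains the core. It also contains one node of $X$ that has degree three in $\Gamma$, together with its rotation at the time the record was made. By Claim~\ref{clm:touch}, one query to Theorem~\ref{thm:HR} then tells whether the stored core must be reversed to match the current embedding. If $X$ has no such node, mirroring does not change it. Mirroring never changes $\omega_X$.

Let $Y$ be a connected union of disjoint pieces $X_1,\dots,X_m$. Its \emph{skeleton} is the plane graph obtained from $\Gamma[Y]$, with its dangling ports, by replacing each $X_j$ with its core. It can be built from the records in time $O(\sum_j|\partial X_j|\log^2n)$.

\begin{claim}\label{clm:skeleton}
Let $Q$ be the skeleton of $Y$. Two ports of $Y$ lie in the same hole if and only if they lie in the same face of $Q$. If $Y$ is a piece, then for a suitable $T_Y$ we can compute the following in time linear in the size of $Q$:
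\begin{itemize}
\item the core of $Y$,
\item the values of $\omega_Y$ on the edges between different $X_j$, and
\item numbers $c_j\in\{-1,0,1\}$ such that $\omega_Y=c_j\,\omega_{X_j}$ on $\Gamma[X_j]$, with $c_j=0$ unless $X_j$ has two holes.
\end{itemize}
\end{claim}
\begin{proof}
Let $T_Y$ be the union of the trees $T_{X_j}$ and a spanning tree of $Q$. Since $Y$ is connected, a region bounded by loops of $X_j$ that contains no port of $X_j$ contains no other piece and no port of $Y$. Hence a non-essential loop of $X_j$ separates no two ports of $Y$. Likewise, an essential loop of $X_j$ separates the ports of $Y$ exactly as the kept loop of $X_j$ does.

Thus the loops that are missing from $Q$ affect neither the holes nor the core of $Y$. We contract the spanning tree of $Q$ and find and orient the essential loops in a scan of the resulting rotation. We let $c_j$ be the value of $\omega_Y$ on the kept loop of $X_j$. The other essential loops of $X_j$ are parallel to it and get the same value.
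\end{proof}

\paragraph{Summaries.}
A piece $X$ with two holes is \emph{wound} if $\Gamma[X]$ has a directed closed walk of nonzero winding, and \emph{unwound} otherwise. Pieces with fewer holes are neither. The record says which case applies.

For ports $p$ and $q$, let $W_X(p,q)$ be the set of windings of directed walks in $\Gamma[X]$ from the inner end of $p$ to that of $q$. If $X$ is unwound, then closed subwalks can be removed without changing the winding, so $W_X(p,q)\subseteq[-|X|,|X|]$.

\begin{definition}[Summary]
A \emph{summary} of $X$ is a digraph with $O(|\partial X|\log n)$ arcs and integer arc labels. It has the ports among its vertices, and every cycle in it contains a port. For all ports $p$ and $q$:
\begin{enumerate}
\item[(S1)] It has a walk from $p$ to $q$ if and only if $p$ reaches $q$ in $X$.
\item[(S2)] If $X$ is unwound, then the total label of every such walk lies in $W_X(p,q)$, and the minimum and maximum of $W_X(p,q)$ are attained whenever this set is nonempty.
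\end{enumerate}
If $X$ is not unwound, all labels are zero.
\end{definition}

For a single node, a two-way star on its ports is a summary. The rest of this subsection proves the following lemma.

\begin{lemma}\label{lem:merge}
The record of an inner piece $Y$ can be computed from the records of its children in time $O(\load(Y)\log^2 n)$.
\end{lemma}

\paragraph{Lines and Positions.}
In each hole of $Y$, draw a circle through the tips of its ports and remove the inside of that circle. If $Y$ has two holes, it is now drawn in an annulus.

Suppose that $Y$ is unwound. There is a curve from $A$ to $B$ that crosses each essential loop once and crosses nothing else. We cut the annulus along it and glue copies of the resulting disk, indexed by \emph{periods} $z\in\mathbb Z$, into a strip. A walk of winding $z'$ that starts in period $z$ ends in period $z+z'$. The strip has two boundary \emph{lines}, one for each hole. For a hole with $k$ ports, we give the copy of its $i$-th port in period $z$ the \emph{position} $zk+i$. By the form of the core, positions increase from left to right on both lines. Reachability between positions refers to the strip.

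If $Y$ is not unwound, we use only period $0$. The line of a hole is then the list $1,\dots,k$ of its ports, and reachability refers to $Y$ itself.

In both cases, let $\maxout(x)$ be the largest position on the line of $x$ that $x$ reaches. Let $\minin(x)$ be the smallest position on that line that reaches $x$.

\begin{claim}\label{clm:structure}
The following statements hold.
\begin{enumerate}
\item For positions $x<y$ on one line, $x$ reaches $y$ if and only if $y\le\maxout(x)$ and $\minin(y)\le x$. The mirrored statement holds for $x>y$.
\item If $Y$ is unwound and $x$ reaches $y$ on the line of a hole with $k$ ports, then $|x-y|<k$.
\item Let $Y$ be unwound and let $x,y$ lie on different lines. Then $x$ reaches $y$ if and only if $y$ is reached from some position on the line of $x$, and $y$ lies between the smallest and the largest position of its own line that $x$ reaches, inclusive.
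\item Let $Y$ be wound and let $p,q$ be ports in different holes. Then $p$ reaches $q$ if and only if $p$ reaches some port in the hole of $q$, and $q$ is reached from some port in the hole of $p$.
\end{enumerate}
\end{claim}
\begin{proof}
The conditions in (1), (3) and (4) are clearly necessary. Two finite walks in the strip lie in a disk, so Fact~\ref{fact:cross} applies to them.

(1) If $\minin(y)=x$ or $\maxout(x)=y$, we are done. Otherwise $\minin(y)<x<y<\maxout(x)$, and we apply Fact~\ref{fact:cross} to the walks from $\minin(y)$ to $y$ and from $x$ to $\maxout(x)$.

(2) Assume $y\ge x+k$; the other case is symmetric. If $y=x+k$, the walk projects to a closed walk of winding $1$. If $y>x+k$, then $x<x+k<y<y+k$, so the walk meets its own translate by one period. It therefore visits two copies of one node in adjacent periods. The part between these visits projects to a directed closed walk of winding $\pm1$. Both cases contradict that $Y$ is unwound.

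(3) Let $x$ reach $y^-$ and $y^+$ with $y^-<y<y^+$, and let $x'$ reach $y$. If $x'=x$, we are done. If $x'<x$, the walk from $x'$ to $y$ alternates with the walk from $x$ to $y^-$. If $x'>x$, it alternates with the walk from $x$ to $y^+$. In both cases $x$ reaches $y$.

(4) A directed closed walk of nonzero winding contains a simple directed cycle of nonzero winding. This cycle separates the two holes, so every walk between them meets it. Hence $p$ reaches the cycle, and the cycle reaches $q$.
\end{proof}

We encode these relations with a standard range tree.

\begin{claim}\label{clm:gadget}
Given a list of $k=O(n)$ \emph{targets} with integer keys, we can build in time $O(k\log n)$ an acyclic digraph on the targets and some further vertices, with $O(k\log n)$ arcs, that has the following property. For any interval $I$ of the list and any threshold $\theta$, we can find in time $O(\log^2n)$ a set of $O(\log n)$ vertices from which exactly the targets in $I$ with key at most $\theta$ are reachable.
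\end{claim}
\begin{proof}
Build a balanced binary tree over the list, and sort the targets of each subtree by key. For each entry of each sorted list, create a vertex with one arc to its target and one arc to the vertex of the preceding entry. The interval $I$ is a union of $O(\log n)$ subtrees. In each of them, take the last entry with key at most $\theta$, if there is one.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:merge}]
Claim~\ref{clm:skeleton} gives the core. Let $U$ be the union graph of the children $X_1,\dots,X_m$. It has $O(\load(Y)\log n)$ arcs and satisfies (S1) for $Y$.

\emph{Deciding whether $Y$ is wound.}
Suppose that $Y$ has two holes. If a child with $c_j\ne0$ is wound, then so is $Y$. Assume that there is no such child. We label the arcs between children by $\omega_Y$ and multiply the labels in the summary of $X_j$ by $c_j$.

Every walk between ports in $U$ now corresponds to a directed walk in $\Gamma[Y]$ whose winding is its total label. Conversely, take a directed walk in $\Gamma[Y]$ between inner ends of ports of children, and cut it at the edges between children. By (S1) and (S2), each part can be replaced by a walk in a summary whose label is at least as large. It can also be replaced by one whose label is at most as large.

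A closed walk of nonzero winding cannot stay inside one child, and every cycle of $U$ contains a port. Hence $Y$ is wound if and only if $U$ has a cycle of nonzero label. If $Y$ is unwound, then $U$ satisfies (S2) for $Y$.

To test for such a cycle, we define a potential $\varphi$ in each strong component of $U$ by summing labels along an out-tree. All cycles have label zero if and only if every arc $(v,v')$ inside a component has label $\varphi(v')-\varphi(v)$. Unless $Y$ turns out to be unwound, we now set all labels and potentials to zero.

\emph{Extreme positions.}
Fix a hole with $k$ ports. For a vertex $v$ of $U$, let $M(v)$ be the maximum of $zk+i$ over all walks of label $z$ from $v$ to the $i$-th port of this hole, and $-\infty$ if there is none. The quantity $M(v)+k\varphi(v)$ is constant on each strong component. So one pass over the components in reverse topological order computes $M$.

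For a port $p$ of $Y$, the value $M(p)$ is the largest position on this line that the copy of $p$ in period $0$ reaches. The smallest such position, and the extreme positions that reach this copy, are computed in the same way. The values for other periods follow by translation.

\emph{Pairs in the same hole.}
Let the \emph{window} consist of periods $0$ and $1$ if $Y$ is unwound, and of period $0$ otherwise. We apply Claim~\ref{clm:gadget} to the positions $y$ in the window, with keys $\minin(y)$. The target for the copy of $q$ in period $z$ gets an arc of label $z$ to the port $q$.

For each position $x$ in the window, say the copy of $p$ in period $z$, we add arcs of label $-z$ from the port $p$ to the vertices for the interval $(x,\maxout(x)]$ and the threshold $x$. A mirrored copy of this construction handles $y<x$. By Claim~\ref{clm:structure}(1), this represents exactly the reachable pairs in the window, each with its winding. By Claim~\ref{clm:structure}(2), every reachable pair on the line has a translate in the window.

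\emph{Pairs in different holes.}
We describe walks from $A$ to $B$; the other direction is the same. Let $B'$ be the set of ports in $B$ that are reached from $A$.

If $Y$ is wound, we add one new vertex. It has an arc from every port in $A$ that reaches $B$, and an arc to every port in $B'$. This is correct by Claim~\ref{clm:structure}(4).

If $Y$ is unwound, we apply Claim~\ref{clm:gadget} to $B'$ with equal keys, and join each target to its port. Let $p\in A$ reach $B$. Let $y^-$ and $y^+$ be the extreme positions on the line of $B$ that $p$ reaches from period $0$, and let $z^-$ and $z^+$ be their periods. For each $z\in\{z^-,z^-+1,z^+-1,z^+\}$, the ports of $B'$ whose copy in period $z$ lies in $[y^-,y^+]$ form an interval. We connect $p$ to this interval by arcs of label $z$.

By Claim~\ref{clm:structure}(3), for $q\in B'$ the set $W_Y(p,q)$ consists of the periods in which the copy of $q$ lies in $[y^-,y^+]$. If this set is nonempty, its minimum is $z^-$ or $z^-+1$, and its maximum is $z^+$ or $z^+-1$. So both are represented.

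All arcs for which we named no label have label zero. A walk between ports in the resulting digraph is a concatenation of the connections above, each of which corresponds to a directed walk in $\Gamma[Y]$. This gives (S1) and (S2). We used $O(1)$ acyclic gadgets and $O(\log n)$ further arcs per port, which gives the size and time bounds.
\end{proof}

\subsection{Implementing the Rebuild}\label{sec:rebuild}

A \emph{group} is a set of atoms whose union is a piece. Its \emph{weight} is the total number of ports of its atoms. We first show how to split a group without creating a third hole.

\begin{lemma}\label{lem:split}
Let $Y$ be a group of weight $N$ with at least two atoms, each with at most $b$ ports. Let the atoms have nonnegative \emph{masses} of total $M>0$. Given the skeleton $Q$ of $Y$, we can partition $Y$ into groups in time $O(N\log n)$ such that
\begin{enumerate}
\item every part is a single atom or has mass at most $M/2$, and
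\item at most $42\sqrt{bN}$ edges of $\Gamma$ join different parts.
\end{enumerate}
\end{lemma}

\paragraph{The Splitting Procedure.}
We may assume $b\le N$. Remove the dangling ports from $Q$, put a new vertex into each face, and join it to all corners of that face. Every face of the resulting connected plane graph $T$ is bounded by a closed walk of length three. Let $s$ and $t$ be the new vertices in the two holes. If there is one hole, both denote its vertex. If there is none, both denote an arbitrary new vertex.

An atom $X$ has weight $w(X)=|\partial X|$, and new vertices have weight and mass zero. Let $d(v)$ be the least weight of a path from $s$ to $v$, counting both ends. Let $\pi(v)$ be the path to $v$ in a fixed shortest-path tree.

\emph{Layers.}
Set $\ell=\lceil\sqrt{bN}\rceil\ge b$. For an offset $\tau\in\{0,\dots,\ell-1\}$, put $\tau_j=\tau+j\ell$ for $j\ge0$. We call $v$ \emph{crossed} if $d(v)-w(v)\le\tau_j<d(v)$ for some $j$. Exactly $w(v)$ offsets make $v$ crossed. The total weight of the crossed vertices is therefore $\sum_vw(v)^2/\ell\le bN/\ell\le\ell$ on average. We fix an offset for which it is at most $\ell$.

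\emph{Cells.}
The \emph{cells} are the root cell $V(T)$ and, for each $j\ge0$, the components of $T[\{v:d(v)>\tau_j\}]$. They form a rooted tree under inclusion. For a non-root cell $Z$, let $\rim(Z)$ be the set of its vertices that have a neighbor outside $Z$. The rim of the root cell is $\{s\}$.

\emph{Three root paths.}
The edges outside the shortest-path tree form a spanning tree of the dual of $T$. Move the mass of each vertex to one incident face. Choose a face whose removal splits the dual tree into subtrees of mass at most $M/2$, and let $u_1,u_2,u_3$ be its corners.

\emph{The separator.}
Let $Z_1$ be the smallest cell of mass more than $M/2$, and let $Z_2$ be the smallest cell that contains $Z_1$ and $t$. Pick any $u_0\in Z_1$, and call $u_0,u_1,u_2,u_3,t$ the \emph{marked} vertices. For a cell $Z$, let $S(Z)$ consist of
\begin{itemize}
\item $\rim(Z)$,
\item for each marked $u\in Z$, the vertices of $\pi(u)$ that lie in $Z$ but in no child of $Z$, and
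\item the rim of each child of $Z$ that contains a marked vertex.
\end{itemize}
Let $S=\{s,t\}\cup S(Z_1)\cup S(Z_2)$. Each atom in $S$ becomes a part by itself. The other parts are the components of $Q-S$.

\paragraph{Analysis.}
We bound the weight of $S$, then the mass of the parts, and then their number of holes.

\begin{claim}\label{clm:sep}
For every cell $Z$, the set $S(Z)$ is connected in $T$. Moreover, $w(S)\le21\ell$.
\end{claim}
\begin{proof}
Let $Z$ be a non-root cell for the threshold $\tau_j$. The set $\{v:d(v)\le\tau_j\}$ is connected, and every cell for this threshold is adjacent to it. So both $Z$ and its complement are connected, and the edges between them form a simple cycle in the dual. Consecutive edges of this cycle lie on a common triangle, so their ends in $Z$ are equal or adjacent. Hence $\rim(Z)$ is connected. A vertex $v\in\rim(Z)$ has a neighbor with $d$-value at most $\tau_j$. Thus $d(v)-w(v)\le\tau_j<d(v)$, and $v$ is crossed.

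The value $d$ does not decrease along $\pi(u)$. For $u\in Z$, the path therefore meets $Z$ in a final segment, which starts at a vertex $v\in\rim(Z)$. We have $d(v)\le\tau_j+b\le\tau_{j+1}$, so $v$ lies in no child of $Z$. The vertices of the segment outside the children are those with $d$-value at most $\tau_{j+1}$. They form a subpath of weight at most $\ell+b\le2\ell$ that starts at $v$. If $u$ lies in a child, the next vertex of $\pi(u)$ is in the rim of that child. For the root cell the same holds with $v=s$.

This shows that $S(Z)$ is connected. All rims together have weight at most $\ell$, and $S$ contains at most ten subpaths of weight at most $2\ell$.
\end{proof}

\begin{claim}\label{clm:components}
Every component $C$ of $T-S$ has mass at most $M/2$ and is adjacent to at most two components of $T[S]$.
\end{claim}
\begin{proof}
We use the following observation. If $\rim(Z)\subseteq S$ and $C$ meets $Z$, then $C$ and all its neighbors lie in $Z$.

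\emph{Mass.}
If $C$ is disjoint from $Z_1$, its mass is less than $M/2$. So let $C\subseteq Z_1$. If $C$ meets a child of $Z_1$ that contains a marked vertex, then it lies in that child, which has mass at most $M/2$.

Otherwise $C$ avoids $\pi(u_1)\cup\pi(u_2)\cup\pi(u_3)$, because each vertex of these paths in $Z_1$ lies in $S(Z_1)$ or in such a child. Each subtree of the dual tree at the chosen face is cut off by the fundamental cycle of an edge of that face. The vertices of these cycles lie on the three paths. So all faces incident to $C$ lie in one subtree, and $C$ has mass at most $M/2$.

\emph{Adjacency.}
By Claim~\ref{clm:sep}, $S$ is the union of the four connected sets $\{s\}$, $\{t\}$, $S(Z_1)$ and $S(Z_2)$. We show that two of them cover the neighbors of $C$.

Suppose that $C$ is disjoint from $Z_2$. The only vertex of $S$ outside $Z_2$ is $s$, and the neighbors of $C$ in $Z_2$ lie in $\rim(Z_2)$. So $\{s\}$ and $S(Z_2)$ suffice.

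Now let $C\subseteq Z_2$. Its neighbors lie in $Z_2$, and $s\in Z_2$ implies $s\in S(Z_2)$, so $\{s\}$ is not needed. If $Z_1=Z_2$, only two sets remain. Otherwise, let $Z'$ be the child of $Z_2$ that contains $Z_1$. It contains $u_0$, so $\rim(Z')\subseteq S(Z_2)$. It does not contain $t$, by the choice of $Z_2$.
\begin{itemize}
\item If $C\subseteq Z'$, then $t$ is not a neighbor of $C$. So $S(Z_1)$ and $S(Z_2)$ suffice.
\item If $C$ is disjoint from $Z'$, then its neighbors in $S(Z_1)\subseteq Z'$ lie in $\rim(Z')$. So $S(Z_2)$ and $\{t\}$ suffice.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Every edge between different parts is a port of an atom in $S$. So there are at most $21\ell\le42\sqrt{bN}$ such edges.

Let $Y'$ be a component of $Q-S$. It lies in one component of $T-S$, so it has mass at most $M/2$. Each port of $Y'$ is an edge to an atom in $S$, or it is a port of $Y$ and shares its corner with an edge of $T$ to $s$ or $t$. A component of $T[S]$ is connected and disjoint from $Y'$, so it lies in a single face of $Q[Y']$. By Claim~\ref{clm:components}, the ports of $Y'$ lie in at most two faces of $Q[Y']$. By Claim~\ref{clm:skeleton}, $Y'$ is a group.

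The graph $T$ has size $O(N)$. We compute $d$ by Dijkstra's algorithm, and the tree of cells by adding vertices to a union-find structure in order of decreasing $d$. The remaining steps take linear time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:coarsen}]
Atoms without ports remain roots and are not inspected. We build the skeleton of the other atoms. Its components are groups without ports. Put $\sigma=42b\sqrt\rho$. To \emph{split by weight} means to apply Lemma~\ref{lem:split} with masses $w$. We proceed in three phases.

\emph{Phase 1: small weight.}
While a group has weight more than $\rho b$, we split it by weight. For each $j\ge0$, the groups of weight in $(2^j\rho b,\,2^{j+1}\rho b]$ that get split are disjoint. So there are at most $P/(2^j\rho b)$ of them, and each cuts at most $42b\sqrt{2^{j+1}\rho}$ edges. Summing over $j$, the resulting groups have $O(P/\sqrt\rho)$ ports in total. From now on, every split cuts at most $\sigma$ edges.

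\emph{Phase 2: few ports.}
While a group has $\beta>8\sigma$ ports, we split it, and let the mass of an atom be its number of ports of the group. Each part then has at most $\beta/2+\sigma\le5\beta/8$ ports. All parts together have at most $\beta+2\sigma$ ports.

Let $\Phi$ be the sum of $\beta-4\sigma$ over all groups with $\beta>8\sigma$ ports. A split lowers $\Phi$ by at least $4\sigma$ if no part has more than $8\sigma$ ports. It lowers $\Phi$ by at least $\beta/2-\sigma\ge3\sigma$ if one part does, and by at least $2\sigma$ if several do. So each split lowers $\Phi$ by at least the number of ports that it adds, and this phase at most doubles the total number of ports. The resulting groups are the roots of the forest.

\emph{Phase 3: the trees.}
We split each root by weight, recursively, down to single atoms. The parts of a group become its children. A split at depth $j$ cuts at most $\sigma2^{-j/2}$ edges. Hence every group in the forest has at most $8\sigma+\sum_{j\ge0}\sigma2^{-j/2}\le12\sigma$ ports, and load at most $14\sigma$. Finally, we compute the records bottom-up by Lemma~\ref{lem:merge}.

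Each phase has recursion depth $O(\log n)$. The groups at one depth are disjoint, so their weights sum to at most $P$, and the load of a group is at most its weight. The total time is thus $O(P\log^3n)$. The three properties hold for a large enough constant $K$.
\end{proof}

\subsection{Analyzing the Main Algorithm}\label{sec:analysis}

All pieces of level $i\ge1$ stem from the last rebuild of that level. So a node has at most $LK\log n\le D-1$ proper ancestors. This is where the recourse is additive: a touch deletes only these ancestors, and the children that it releases cause no further deletions.

\begin{proof}[Proof of Invariant~\ref{inv:main}]
The partition $\cP_0$ consists of at most $6n$ nodes with at most three ports each. So the bounds $b_0=3$ and $P_0=18n$ always hold.

For $i\ge1$, we show by induction on $i$ that the bounds hold whenever counter $i$ is less than $x_i$. This suffices, because all counters satisfy this condition between operations. Initially $\Gamma$ is empty, which we treat as a rebuild of every level.

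When level $i$ is rebuilt, either $i=1$ or counter $i-1$ is less than $x_{i-1}$. So the bounds hold for $\cP_{i-1}$. Since $q_{i-1}=q_i^2$, Lemma~\ref{lem:coarsen} produces pieces of load at most
\[
Kb_{i-1}\sqrt{q_i}=b_i ,
\]
and the total number of ports of $\cP_i$ is at most
\[
KP_{i-1}/(2\sqrt{q_i})=P_i/2 .
\]
The ports and the load of an inner piece never change, and $b_0\le\dots\le b_L$. This gives the bounds for individual pieces.

Until level $i$ is rebuilt again, $\cP_i$ changes only through touches. A touch deletes at most $D-1$ pieces of level at most $i$, and each deletion adds at most $b_i$ ports to $\cP_i$. The touched node itself gains at most $3\le b_i$ ports. Fewer than $x_i$ touches therefore add at most $x_iDb_i\le q_ib_i=P_i/6$ ports.
\end{proof}

\begin{lemma}\label{lem:time}
The amortized time per touch is $\Ot(\sqrt n)$.
\end{lemma}
\begin{proof}
A touch deletes fewer than $D$ pieces, each with at most $b_L$ children, and updates $L+1$ lists. This takes $O(DLb_L)=\Ot(\sqrt n)$ time. We charge the cost of discarding a piece in a rebuild to its creation.

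By Lemma~\ref{lem:coarsen}, a rebuild that starts at level $i$ takes time
\[
\sum_{j=i}^{L}\Ot(P_{j-1})=\Ot\bigl(\sqrt{nq_{i-1}}\bigr)=\Ot(q_i\sqrt n).
\]
We charge this to the at least $x_i\ge q_i/(2D)$ touches recorded by counter $i$, which is then reset. Each touch is charged $\Ot(\sqrt n)$ at most once per level.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The update time follows from Claim~\ref{clm:touch} and Lemma~\ref{lem:time}.

In a query, $\cX$ is a partition of all nodes into pieces with valid summaries, and it contains $\{\hat u\}$ and $\{\hat v\}$. So the search in $U(\cX)$ decides whether $\hat u$ reaches $\hat v$ in $\Gamma$. Pieces without ports can be ignored. By Invariant~\ref{inv:main} and $q_L<D^2$, the partition $\cX$ has at most $P_L+2Db_L=\Ot(\sqrt n)$ ports. Hence $U(\cX)$ can be built and searched in worst-case time $\Ot(\sqrt n)$.
\end{proof}

\subsection{Maintaining Strong Connectivity}

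\begin{proof}[Proof of Corollary~\ref{cor:strong}]
The graph $G$ is strongly connected if and only if it has no isolated vertex and $\Gamma$ is strongly connected. When we create an inner piece $Y$, we run a linear-time test on the union graph of its children.
\begin{itemize}
\item If $Y$ has ports, it \emph{passes} if every port of a child reaches a port of $Y$ and is reached from one.
\item If $Y$ has no ports, it passes if the ports of its children lie in one strong component.
\end{itemize}
We claim that a nonempty $\Gamma$ is strongly connected if and only if all inner pieces pass and one of the following holds:
\begin{enumerate}
\item $\cP_L$ consists of a single piece, or
\item every piece of $\cP_L$ has ports, and all these ports lie in one strong component of $U(\cP_L)$.
\end{enumerate}

Suppose that $\Gamma$ is strongly connected. A piece without ports then contains all nodes. In a piece with ports, every node has directed paths to and from the outside, and these go through ports. So the conditions hold.

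Conversely, suppose that all inner pieces pass. By induction on the height, every node of a piece with ports reaches the inner end of one of its ports, and is reached from one. In case 1, the test of the single piece then shows that $\Gamma$ is strongly connected. In case 2, the condition on $U(\cP_L)$ does.

We keep counts of the isolated vertices, of the pieces that fail, and of the pieces without ports. After each update, we search $U(\cP_L)$ in time $\Ot(P_L)=\Ot(\sqrt n)$.
\end{proof}

\subsection{Towards Worst-Case and Faster Bounds}

Our update bound is amortized for two reasons: the rebuilds, and the number of flips in Theorem~\ref{thm:HR}. We do not prove a worst-case update bound, and so we do not improve on \cite{Sub93} in that respect.

We also do not claim that $\sqrt n$ is optimal. For exact distances in weighted planar graphs there is a conditional lower bound of $n^{1/2-o(1)}$ \cite{AD16}, but offline reachability can be solved faster than that \cite{KW26}. In our hierarchy, a single touch can expose about $\sqrt n$ ports. An online algorithm below this bound would have to avoid examining the whole boundary of a large piece.

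\end{document}
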